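\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\rest}{\mathbin{\restriction}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
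\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{quest}[thm]{Question}

\title{Comparing Dedekind-finite sets without an inaccessible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set is \emph{Dedekind-finite} if it has no countably infinite subset. Without the Axiom of Choice such a set can be infinite, and a question going back to Tarski asks whether the Dedekind-finite cardinals can nevertheless be linearly ordered. Sageev answered this positively in 1981, assuming the consistency of an inaccessible cardinal. In this paper we remove the inaccessible. We show that every model of $\ZFC$ has a symmetric extension in which there is an infinite Dedekind-finite set and any two Dedekind-finite sets are comparable. The Dedekind-finite cardinals of this model form an ultrapower of the natural numbers. The construction uses a forcing of types in variables, in the style of Karagila and Schilhan, together with structural Ramsey theory.
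\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Any two finite sets can be compared in size. Dedekind's definition of finiteness retains a good part of finite arithmetic even in $\ZF$, where it no longer agrees with the usual one, and it is natural to ask whether it can also retain comparability. Tarski \cite{Tarski} showed that a single infinite Dedekind-finite set gives rise to a chain of Dedekind-finite cardinals ordered like the real line. The familiar models have incomparable ones too. In the basic Cohen model, for instance, it suffices to split the set of Cohen reals according to their first digit. The question of whether incomparable Dedekind-finite cardinals are unavoidable goes back to Tarski; see \cite{Truss} for background.

The arithmetic of these cardinals was studied in depth by Ellentuck \cite{Ellentuck}. Sageev \cite{Sageev} then constructed a model in which they are linearly ordered and form a nonstandard model of arithmetic. His construction starts from an inaccessible cardinal. Nothing in the statement suggests large cardinal strength, but as far as we know the hypothesis has not been eliminated since.

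The obvious plan is to fix a Dedekind-finite set $A$ and add the missing injections generically. There are two difficulties. The directions of the injections have to be chosen coherently, or else composing them will enumerate an infinite subset of $A$. More seriously, the plan feeds itself. The generic injections come in families which are again Dedekind-finite, and these families have to be compared as well.

Our starting point is the recent work of Karagila and Schilhan \cite{KS} on symmetric extensions. They observe that a filter only needs to meet the \emph{symmetric} dense sets, and they use this to put every set into a symmetric extension of $\mathrm{HOD}$ \cite[Theorem~12.2]{KS}. Their conditions are descriptions of tuples of variables, their group does nothing but rename variables, and a dense set is met by renaming a witness. We use a system of the same kind. Its advantage is that we never have to build a homogeneous structure carrying all the required injections at once. It is enough to say which finite descriptions are allowed and to amalgamate them.

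The new ingredient is that our variables form a locally compact space, and that the injections depend continuously on them. A convergent sequence of injections is no more dangerous to $A$ than a finite one, and such sequences make all the unwanted families Dedekind-infinite. The directions are then chosen by ultrafilters obtained from a theorem of structural Ramsey theory. In this way we prove that Tarski's question has a positive answer relative to $\ZF$ alone (see Theorem~\ref{thm:main} and Corollary~\ref{cor:con}). We also identify the Dedekind-finite cardinals of the model with an ultrapower of $\omega$ (see Theorem~\ref{thm:arithmetic}).

Several of the auxiliary ideas are borrowed. The passage from the Ramsey property to invariant ultrafilters is that of Blass \cite{Blass} and of Kechris, Pestov and Todorcevic \cite{KPT}; see \cite{Ransom} for a recent account in symmetric extensions. Measuring a set by counting its finite pieces is in the spirit of \cite{Ellentuck} and of the numerosities of \cite{BDN}. Our way of representing the elements of $A$ by pure sets follows the transfer theorems of Jech--Sochor and Pincus \cite{Jech,Pincus}, and the proof that least supports exist is modelled on the one for Mostowski's ordered model \cite{Jech}.

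\section{Preliminaries}

We work in a model $V$ of $\ZFC$. Two sets are \emph{comparable} if one of them injects into the other.

\subsection{Symmetric extensions}

Our notation is that of \cite{KS}. A \emph{symmetric system} $\sS=(\PP,\sG,\sF)$ consists of a forcing notion, a group acting on it by automorphisms, and a normal filter of subgroups. The class of hereditarily symmetric names is $\HS=\bigcup_\alpha\HS_\alpha$, and $V[G]_\sS=\{\dot x^G:\dot x\in\HS\}$. If $X$ is a set of names, then $X^\bullet$ is the canonical name for the set of their values, and similarly for tuples and sequences. We write $\Vdash$ for the forcing relation of $\sS$. It satisfies the symmetry lemma: $p\Vdash\varphi(\dot x)$ implies $\pi p\Vdash\varphi(\pi\dot x)$ for $\pi\in\sG$.

A set $D\subseteq\PP$ is \emph{symmetric} if some group in $\sF$ fixes it setwise. A filter is \emph{$\sS$-generic} if it meets all symmetric dense sets in $V$. Every $\PP$-generic filter is of course $\sS$-generic.

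\begin{thm}[{\cite[Theorem~2.9 and the remarks following it]{KS}}]\label{thm:forcing}
Let $G$ be $\sS$-generic. Then $V[G]_\sS\models\ZF$, and for $\dot x\in\HS$ we have $V[G]_\sS\models\varphi(\dot x^G)$ if and only if some $p\in G$ forces $\varphi(\dot x)$.
\end{thm}

\subsection{Structural Ramsey theory}

Consider a finite language with symbols for relations and for partial functions. An \emph{ordered structure} is one in which a distinguished relation $<$ is a linear order. An \emph{embedding} is an injection $h$ which preserves the relations in both directions, such that for every function symbol $g$ the value $g(h\bar a)$ is defined exactly when $g(\bar a)$ is, and then equals $h(g(\bar a))$. We need the following extension of the Ne\v set\v ril--R\"odl theorem.

\begin{thm}[{\cite{HN}, \cite[Theorem~1.3]{EHN}}]\label{thm:ramsey}
Let $\mathbf T$ and $\mathbf B$ be finite ordered structures. There is a finite ordered structure $\mathbf C$ such that for every $2$-colouring of the embeddings $\mathbf T\to\mathbf C$ there is an embedding $h\colon\mathbf B\to\mathbf C$ for which all the maps $h\circ e$, with $e\colon\mathbf T\to\mathbf B$ an embedding, have the same colour.
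\end{thm}

\section{Variables and diagrams}

In this section we introduce the variables and the descriptions that will make up our conditions.

\subsection{Cells}

Let $Z$ be the countable set of triples $s=\langle k,i,u\rangle$, where $k,i<\omega$ and $u\in\omega^{\leq k}$. We call its elements \emph{nodes}. The \emph{rank} of $s$ is $\rk(s)=k-|u|$, and $s$ is a \emph{root} if $u$ is empty. For $v\in\omega^{\leq\rk(s)}$ we write $s\cat v=\langle k,i,u\cat v\rangle$, and we let
\[N_m(s)=\{s\}\cup\{s\cat v: v\neq\emptyset,\ v(0)\geq m\}.\]
One should think of $s$ as the limit of the nodes $s\cat n$, and of the $N_m(s)$ as its neighbourhoods. If $\rk(s)=0$, then $N_m(s)=\{s\}$.

When $\rk(s)=\rk(s')$, the \emph{canonical map} $N_m(s)\to N_m(s')$ sends $s\cat v$ to $s'\cat v$. The \emph{standard order} of $N_m(s)$ is the Kleene--Brouwer order. That is, $s\cat v$ precedes $s\cat v'$ if $v$ properly extends $v'$, or if $v$ is smaller at the first place where they differ. Its last element is $s$.

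An \emph{$m$-cell} is a set $N_m(\langle k,i,u\rangle)$ where all entries of $u$ are below $m$. Its rank is that of $\langle k,i,u\rangle$. For each $m$ the $m$-cells partition $Z$, and each of them is a finite union of $(m+1)$-cells.

\begin{definition}
A set $C\subseteq Z$ is \emph{bounded} if for some $m$ it is a finite union of $m$-cells. Let $C$ be bounded.
\begin{enumerate}
\item An injection $C\to Z$ is \emph{cellular} if for some $m$ it maps each $m$-cell of $C$ canonically onto an $m$-cell of the same rank.
\item A linear order of $C$ is \emph{tame} if for some $m$ each $m$-cell of $C$ is an interval and carries its standard order.
\item A function on $C$ is \emph{locally constant} if for some $m$ it is constant on each $m$-cell of $C$.
\end{enumerate}
In each case it is understood that $C$ is a union of $m$-cells. We let $\sG$ be the group of permutations of $Z$ which are cellular on some bounded set and are the identity outside it. We write $\fix(C)$ for the pointwise stabiliser of $C$ in $\sG$.
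\end{definition}

If one of these properties is witnessed by $m$, then it is witnessed by all larger numbers. So finitely many objects always have a common witness. In particular, bounded sets are closed under unions and differences, and cellular maps under inverses and compositions. All the sets $N_m(s)$ are bounded and all canonical maps are cellular.

In a tame order every nonempty bounded set has a last element, and inserting a new cell directly after that element keeps the order tame.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item Every cellular injection extends to an element of $\sG$.
\item If $C\subseteq D$ and $D'$ are bounded, then there is $\pi\in\fix(C)$ with $\pi[D]\cap D'\subseteq C$.
\item Tame orders on $D$ and $D'$ which agree on $D\cap D'$ have a common extension to a tame order on $D\cup D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are infinitely many roots of each rank. So any bounded set has a cellular copy disjoint from any given bounded set. For (1), let $e\colon C\to C'$ be a cellular bijection and take a copy $C''$ of $C$ disjoint from $C\cup C'$. Swap $C$ with $C''$, and then swap $C''$ with $C'$ in the way dictated by $e$. For (2), swap $D\setminus C$ with a copy disjoint from $D\cup D'$. For (3), fix a common witness $m$ and amalgamate the two finite linear orders of $m$-cells.
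\end{proof}

\subsection{Diagrams}

A diagram $p$ will consist of a bounded set $\dom p$ with a tame order, and a finite set $\pt(p)\subseteq\dom p$ of nodes of rank $0$, called \emph{points}. The remaining $z\in\dom p$ are called \emph{parameters}, and each carries a triple $(\sigma_z,e_z,f_z)$. Here $\sigma_z$ is a label called its \emph{sort}, $e_z$ is a cellular injection into $\dom p$, and $f_z$ is a finite injection whose arguments and values are pairs $(F,i)$ with $F\subseteq\pt(p)$ and $i<\omega$.

The points will become the elements of $A$. A parameter $z$ will become an injection between two sets which are defined from $\ran e_z$, and $f_z$ is a finite piece of that injection. Before saying which triples are allowed we fix some terminology.

\begin{definition}\label{def:closed}
Let $p$, $q$ and $t$ be diagrams.
\begin{enumerate}
\item A bounded $C\subseteq\dom p$ is \emph{closed in $p$} if for every parameter $z\in C$ we have $\ran e_z\subseteq C$, and $F\subseteq C\leftrightarrow F'\subseteq C$ whenever $f_z(F,i)=(F',i')$. In this case $p\rest C$ is obtained by restricting everything to $C$. In particular, each $f_z$ is restricted to the pairs $(F,i)$ with $F\subseteq C$.
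\item $q\leq p$ means that $\dom p$ is closed in $q$ and $q\rest\dom p=p$.
\item A cellular injection $e$ on $\dom t$ transports $t$ to a diagram $e(t)$. The sorts are unchanged, $e_z$ becomes $e\circ e_z$, and $(F,i)$ becomes $(e[F],i)$. We call $e$ an \emph{embedding} $t\to p$ if $p\leq e(t)$.
\item $T_t$ is the set of those $q\leq t$ which have no parameters outside $\dom t$, taken up to transport by maps fixing $\dom t$ pointwise. Its elements are the \emph{types over $t$}.
\item Given an embedding $e\colon t\to p$, a set $F$ is \emph{$e$-closed} if $e[\pt(t)]\subseteq F\subseteq\pt(p)$ and $\ran e\cup F$ is closed in $p$. Pulling $p\rest(\ran e\cup F)$ back along $e$ then gives a type $\tp(F/e)\in T_t$. The set $\pt(p)$ is always $e$-closed, and we write $\tp(p/e)$ for its type.
\item For $\nu\colon T_t\to\omega$ we let
\[X_\nu(e,p)=\{(F,i): F\text{ is $e$-closed and }i<\nu(\tp(F/e))\}.\]
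The size of this finite set depends only on $\nu$ and $\tau=\tp(p/e)$. We denote it by $\hat\nu(\tau)$.
\end{enumerate}
\end{definition}

The following definition depends on sets of sorts $\Sigma_1,\Sigma_2,\dots$, which will be chosen in Section~\ref{sec:recursion}. An element of $\Sigma_{n+1}$ is a tuple $(n+1,t,\nu_0,\nu_1,\varepsilon)$, where $t$ is a diagram of level $n$, $\nu_0,\nu_1\colon T_t\to\omega$ and $\varepsilon<2$.

\begin{definition}\label{def:diagram}
A \emph{diagram of level $0$} is a finite linearly ordered set of points. A \emph{diagram $p$ of level $n+1$} consists of a bounded set $\dom p$ with a tame order, a diagram $p^-$ of level $n$ whose domain is a suborder of $\dom p$, and a locally constant assignment of triples $(\sigma_z,e_z,f_z)$ to the nodes $z\in\dom p\setminus\dom p^-$, such that
\begin{enumerate}
\item $\sigma_z=(n+1,t,\nu_0,\nu_1,\varepsilon)\in\Sigma_{n+1}$,
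\item $e_z$ is an embedding $t\to p^-$,
\item $f_z\colon X_{\nu_0}(e_z,p^-)\to X_{\nu_1}(e_z,p^-)$ is an injection, and a bijection if $\varepsilon=0$.
\end{enumerate}
These $z$ are the parameters of level $n+1$. The points and the other parameters of $p$ are those of $p^-$. We allow $p=p^-$, so a diagram of level $n$ is also one of level $n+1$.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $C$ be closed in the diagram $p$.
\begin{enumerate}
\item The intersection of $C$ with another closed set is closed. So is its union with a closed set that has the same points.
\item A bounded $D\subseteq C$ is closed in $p\rest C$ if and only if it is closed in $p$.
\item If $e\colon t\to p$ is an embedding and $\ran e\subseteq C$, then
\[X_\nu(e,p\rest C)=\{(F,i)\in X_\nu(e,p):F\subseteq C\}.\]
\item $p\rest C$ is a diagram.
\end{enumerate}
Moreover, $\leq$ is a partial order and each $T_t$ is countable.
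\end{lemma}

\begin{proof}
Item (1) is immediate. For (2), suppose that $z\in D$ and $f_z(F,i)=(F',i')$, where one of $F,F'$ is contained in $D$. Then both are contained in $C$, so this equation also holds in $p\rest C$. Item (3) and the transitivity of $\leq$ follow from (2), and (4) follows from (3) by induction on the level. Finally, a type over $t$ is determined by finitely much information: a number $m$, the positions of the new points among the $m$-cells of $t$, and one finite injection for each of these cells.
\end{proof}

\section{Completions}

To amalgamate diagrams we must extend their injections to a larger finite set of points. This is only possible if the relevant finite sets have the right sizes. We now choose the sorts so that this can always be arranged.

\subsection{Patchworks and demands}

\begin{definition}
A \emph{patchwork} is a finite set $\sP$ of diagrams, together with a tame order on the union of their domains which extends all their orders, such that for all $p,q\in\sP$ the set $\dom p\cap\dom q$ is closed in both and their restrictions to it agree. A \emph{completion} of $\sP$ is a diagram $r$ whose order extends the given one, such that $r\leq p$ for all $p\in\sP$.
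\end{definition}

\begin{definition}
A \emph{demand} is a pair $(t,S)$, where $t$ is a diagram and $S\subseteq T_t$. A set $\Phi$ of demands on diagrams of level $n$ is \emph{$n$-satisfiable} if the following holds. Suppose that $\sP$ is a patchwork of diagrams of level $n$, and that for $i<l$ we are given $(t_i,S_i)\in\Phi$ and an embedding $e_i$ of $t_i$ into a member of $\sP$. Then $\sP$ has a completion $r$ of level $n$ with $\tp(r/e_i)\in S_i$ for all $i<l$.
\end{definition}

The same demand may occur several times here, with different embeddings. This is where Ramsey theory is needed.

\begin{lemma}\label{lem:ramsey}
Let $E$ be a finite set of embeddings $t\to b$. There is a finite set $H$ of cellular injections on $\dom b$ such that $\{h(b):h\in H\}$ is a patchwork under a suitable order, and such that for every $2$-colouring of $\{h\circ e:h\in H,e\in E\}$ there is $h\in H$ for which $\{h\circ e:e\in E\}$ is monochromatic.
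\end{lemma}

\begin{proof}
We may assume that $E$ and $\dom t$ are nonempty. Fix a common witness $m$ for $t$, $b$ and the members of $E$. Let $\mathbf B$ be the ordered set of $m$-cells of $b$, and call a subset of $\mathbf B$ closed if its union is closed in $b$. By Lemma~\ref{lem:basic}, each tuple $\bar a$ from $\mathbf B$ is contained in a least closed set $\cl(\bar a)$. We expand $\mathbf B$ by:
\begin{enumerate}
\item unary predicates giving the rank of a cell;
\item for $1\leq l,i\leq|\mathbf B|$, the partial function sending an $l$-tuple $\bar a$ to the $i$th element of $\cl(\bar a)$;
\item relations which record, for each increasing enumeration $\bar a$ of a nonempty closed set, the diagram $b\rest\bigcup\bar a$ up to transport by maps that send the cells of one such enumeration canonically to those of another.
\end{enumerate}
Define $\mathbf T$ from $t$ in the same language. By Lemma~\ref{lem:basic}(2), each $e\in E$ induces an embedding $\mathbf T\to\mathbf B$. Let $\mathbf C$ be given by Theorem~\ref{thm:ramsey}.

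Identify the elements of $\mathbf C$ which lie in some copy of $\mathbf B$ with distinct $m$-cells of the appropriate ranks, and order these cells as in $\mathbf C$. Every embedding $\mathbf B\to\mathbf C$ then induces a cellular injection on $\dom b$. Let $H$ be the set of these.

The intersection of two copies of $\mathbf B$ is closed under the functions in (2), so it is a closed set in each of them. The relations in (3) ensure that the two transported diagrams agree on it. Thus we have a patchwork. The map $h\circ e$ is determined by the corresponding embedding $\mathbf T\to\mathbf C$, so the colouring property follows from the choice of $\mathbf C$.
\end{proof}

\begin{lemma}\label{lem:partition}
Let $\Phi$ be $n$-satisfiable, let $t$ be a diagram of level $n$, and let $T_t=S_0\cup S_1$. Then $\Phi\cup\{(t,S_j)\}$ is $n$-satisfiable for some $j<2$.
\end{lemma}

\begin{proof}
Suppose not. For each $j$ there are a patchwork, a finite list of demands from $\Phi$ with embeddings, and a finite set $E_j$ of embeddings of $t$, such that no completion $r$ meets the list and has $\tp(r/e)\in S_j$ for all $e\in E_j$.

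Replacing each patchwork by one of its completions, we may assume that it is a single diagram $b_j$. Transporting by an element of $\sG$, we may assume that $b_0$ and $b_1$ have disjoint domains. Let $b$ be a completion of $\{b_0,b_1\}$, and apply Lemma~\ref{lem:ramsey} to $E=E_0\cup E_1$.

Transport both lists along every $h\in H$. As $\Phi$ is $n$-satisfiable, the patchwork $\{h(b):h\in H\}$ has a completion $r$ meeting all the transported lists. Colour $h\circ e$ by the least $j$ with $\tp(r/h\circ e)\in S_j$, and find $h$ for which this colour has a constant value $j$. If $\pi\in\sG$ extends $h$, then $\pi^{-1}(r)\leq b_j$ is a completion of the kind that was assumed not to exist.
\end{proof}

\subsection{The choice of sorts}\label{sec:recursion}

We define $\Sigma_n$ and a maximal $n$-satisfiable set $\Phi_n$ by recursion on $n$. Satisfiability has finite character, so every $n$-satisfiable set extends to a maximal one. The empty set is clearly $0$-satisfiable, and we let $\Phi_0$ be any maximal $0$-satisfiable set.

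Given $\Phi_n$ and a diagram $t$ of level $n$, let
\[\sU_t=\{S\subseteq T_t:(t,S)\in\Phi_n\}.\]
By maximality this is a filter, which is proper since $\Phi_n$ is $n$-satisfiable. By Lemma~\ref{lem:partition} it is an ultrafilter.

\begin{definition}\label{def:sorts}
$\Sigma_{n+1}$ is the set of all $(n+1,t,\nu_0,\nu_1,\varepsilon)$ such that the function $d=\hat\nu_1-\hat\nu_0$ on $T_t$ satisfies one of the following:
\begin{enumerate}
\item $\varepsilon=0$ and $\{\tau:d(\tau)=0\}\in\sU_t$;
\item $\varepsilon=1$ and $\{\tau:d(\tau)\geq N\}\in\sU_t$ for all $N<\omega$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:step}
$\Phi_n$ is $(n+1)$-satisfiable.
\end{lemma}

\begin{proof}
Let $\sP$ be a patchwork of level $n+1$, given with a finite list of demands from $\Phi_n$ and embeddings. Then $\sP^-=\{p^-:p\in\sP\}$ is a patchwork of level $n$, and the embeddings take their values in its members. Fix a common witness $m$ for all the members of $\sP$.

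Let $c$ be one of the finitely many $m$-cells consisting of parameters of level $n+1$, and let $\sP_c=\{p\in\sP:c\subseteq\dom p\}$. All $p\in\sP_c$ give $c$ the same sort $(n+1,t,\nu_0,\nu_1,\varepsilon)$ and the same embedding $e$. Write $f^p$ for the injection that $p$ assigns to $c$, and let $Y_j=\bigcup_{p\in\sP_c}X_{\nu_j}(e,p^-)$ for $j<2$. Add to our list the demand that $d=0$ at $e$ if $\varepsilon=0$, and the demand that $d\geq|Y_1|$ at $e$ if $\varepsilon=1$. These demands are in $\Phi_n$ by Definition~\ref{def:sorts}.

Let $r^-$ be a completion of $\sP^-$ meeting the enlarged list. By Lemma~\ref{lem:cells} we may assume that its domain is disjoint from all the cells $c$, and we can amalgamate its order with that of $\sP$. It remains to define an injection for each $c$.

Let $p,q\in\sP_c$ and suppose that $f^p(F,i)=(F',i')$, where $F$ or $F'$ is contained in $\dom q$. As $\dom p\cap\dom q$ is closed in $p$ and the two diagrams agree on it, we have $f^q(F,i)=(F',i')$. It follows that $f=\bigcup_{p\in\sP_c}f^p$ is an injection $Y_0\to Y_1$, and a bijection if $\varepsilon=0$. By Lemma~\ref{lem:basic}(3), $Y_j\subseteq X_{\nu_j}(e,r^-)$. The demand we added allows us to extend $f$ by an injection
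\[X_{\nu_0}(e,r^-)\setminus Y_0\to X_{\nu_1}(e,r^-)\setminus Y_1,\]
which is a bijection if $\varepsilon=0$. Assign the extended map to all nodes in $c$.

This defines a diagram $r$ of level $n+1$. If $p\in\sP_c$, then any instance of the extended map in which $F$ or $F'$ is contained in $\dom p$ is an instance of $f^p$. Hence $r\leq p$ for all $p\in\sP$. For the embeddings $e'$ in the original list we have $\tp(r/e')=\tp(r^-/e')$, so the list is met.
\end{proof}

We finish the recursion by extending $\Phi_n$ to a maximal $(n+1)$-satisfiable set $\Phi_{n+1}$. The ultrafilters $\sU_t$ which were already defined do not change. From now on a \emph{diagram} is a diagram of any finite level.

\begin{cor}\label{cor:completion}
Every patchwork has a completion.\qed
\end{cor}

\begin{exmp}\label{ex:tag}
Fix a diagram $t_0$ consisting of one point. Then $(1,t_0,0,0,0)\in\Sigma_1$, where $\nu_0$ and $\nu_1$ are the zero function. A parameter $z$ of this sort has $f_z=\emptyset$, so all it does is single out the point $v\in\ran e_z$. We call it a \emph{tag of $v$}.
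\end{exmp}

\section{The symmetric system}

\begin{definition}
$\PP$ consists of the pairs $(p,h)$, where $p$ is a diagram and $h$ is a countable partial function from $(\dom p\setminus\pt(p))\times\omega_1$ to $2$. We let $(q,k)\leq(p,h)$ if $q\leq p$ and $k\supseteq h$. The group $\sG$ acts by transport, $\sF$ is generated by the groups $\fix(C)$ for bounded $C$, and $\sS=(\PP,\sG,\sF)$.
\end{definition}

The filter $\sF$ is normal, since $\pi\fix(C)\pi^{-1}=\fix(\pi[C])$. We write $h\rest C$ for the restriction of $h$ to $C\times\omega_1$. Note that the points carry no information in $h$.

Fix an $\sS$-generic filter $G$ and let $M=V[G]_\sS$. Every dense set we use below is invariant under some $\fix(C)$, so $G$ meets it. We write $p\in G$ for $(p,\emptyset)\in G$. A set $C$ is \emph{closed in $G$} if it is the domain of some $p\in G$. This $p$ is unique, and we denote it by $G\rest C$.

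A name $\dot x\in\HS$ is \emph{supported by $C$} if $\fix(C)\leq\sym(\dot x)$, and an element of $M$ is supported by $C$ if it has such a name. Suppose that $\dot x$ is supported by $C$ and that $e$ is a cellular injection whose domain contains $C$. Then we let $e\dot x=\pi\dot x$ for any $\pi\in\sG$ extending $e$, and $\dot x[e]=(e\dot x)^G$. These depend only on $e\rest C$.

\subsection{Homogeneity}

\begin{lemma}\label{lem:restriction}
Suppose that $(p,h)\Vdash\varphi(\dot x)$, where $\dot x$ is supported by a set $C$ which is closed in $p$. Then $(p\rest C,h\rest C)\Vdash\varphi(\dot x)$.
\end{lemma}

\begin{proof}
Let $(q,k)\leq(p\rest C,h\rest C)$. By Lemma~\ref{lem:cells} there is $\pi\in\fix(C)$ with $\pi[\dom p]\cap\dom q=C$, and $\{\pi p,q\}$ is a patchwork under some order. If $r$ is a completion, then $(r,\pi h\cup k)$ extends $(q,k)$ and forces $\varphi(\dot x)$.
\end{proof}

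The next lemma is the renaming argument of \cite[Theorem~12.2]{KS}, used in the opposite direction.

\begin{lemma}\label{lem:extension}
Let $(p,h)\in G$ and $(q,k)\leq(p,h)$, where $k\rest\dom p=h$. Then $\pi(q,k)\in G$ for some $\pi\in\fix(\dom p)$. Moreover, every bounded set is contained in one which is closed in $G$.
\end{lemma}

\begin{proof}
Given $(r,l)\leq(p,h)$, choose $\pi\in\fix(\dom p)$ with $\pi[\dom q]\cap\dom r=\dom p$. As in the previous proof, $\pi(q,k)$ and $(r,l)$ are compatible. So the translates of $(q,k)$ by $\fix(\dom p)$ are predense below $(p,h)$, and $G$ contains one of them.

For the second part, let $C$ be bounded and let $r$ be any diagram. Take a node $v\notin C\cup\dom r$ of rank $0$, and let $r'$ be a diagram in which $v$ is the only point and the parameters are the nodes of $C\setminus\dom r$, all of them tags of $v$. Any completion of $\{r,r'\}$ extends $r$ and has $C$ in its domain.
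\end{proof}

In particular, if a patchwork contains some $p\in G$, then it has a completion which lies in $G$ after renaming the nodes outside $\dom p$.

\begin{lemma}\label{lem:gluing}
Let $(p,h)\in G$, let $\dot x$ be supported by $\dom p$, and let $C_0\subseteq\dom p$ be bounded. Suppose that $\dot x[e]=\dot x^G$ for every cellular injection $e$ on $\dom p$ which fixes $C_0$ pointwise and has $e(p,h)\in G$. Then $\dot x^G$ is supported by $C_0$.
\end{lemma}

\begin{proof}
Consider the name
\[\{(r,\pi\dot y):(s,\dot y)\in\dot x,\ \pi\in\fix(C_0),\ r\leq\pi s,\ r\leq\pi(p,h)\}.\]
It is in $\HS$ and is supported by $C_0$. Its value is the union of the sets $(\pi\dot x)^G$ for $\pi\in\fix(C_0)$ with $\pi(p,h)\in G$, and all of these equal $\dot x^G$.
\end{proof}

\subsection{The Dedekind-finite set}

For $z\in Z$, and for $v\in Z$ of rank $0$, define
\begin{align*}
\dot c_z&=\{((p,h),\check\xi):h(z,\xi)=1\},\\
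\dot a_v&=\{((p,h),\dot c_z):z\text{ is a tag of }v\text{ in }p\},\\
\dot A&=\{((p,h),\dot a_v):v\in\pt(p)\}.
\end{align*}
Then $\pi\dot c_z=\dot c_{\pi z}$, $\pi\dot a_v=\dot a_{\pi v}$ and $\pi\dot A=\dot A$, so these names are in $\HS$. We denote their values by $c_z$, $a_v$ and $A$. By a \emph{point of $G$} we mean a point of some $p\in G$. For a finite set $F$ of nodes of rank $0$ we let $\dot a_F=\{\dot a_v:v\in F\}^\bullet$, with value $a_F$.

By density, distinct parameters $z$ have distinct sets $c_z$, and every point of $G$ has a tag. So $v\mapsto a_v$ is injective on the points of $G$.

\begin{prop}\label{prop:A}
In $M$, the set $A$ is infinite, linearly orderable and Dedekind-finite.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:completion} we can always add points, so $A$ is infinite. The name $\{((p,h),(\dot a_u,\dot a_v)^\bullet):u<v\text{ are points of }p\}$ is invariant under $\sG$, and its value linearly orders $A$.

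Let $f\colon\omega\to A$ be in $M$, with a name $\dot f$ supported by a set $C$ which is closed in $G$. We claim that $f$ takes only the finitely many values $a_v$ with $v\in C$. Otherwise some $(q,k)\in G$ with $C\subseteq\dom q$ forces $\dot f(\check n)=\dot a_v$ for a point $v\in\pt(q)\setminus C$. Choose $\rho\in\fix(C)$ with $\rho[\dom q]\cap\dom q=C$, and let $r$ be a completion of $\{q,\rho q\}$. Lemma~\ref{lem:extension}, applied to $(r,k\cup\rho k)\leq(q,k)$, gives $\pi\in\fix(\dom q)$ with $\pi\rho(q,k)\in G$. Then $a_v=f(n)=a_{\pi\rho v}$. This is impossible, since $\pi\rho v\notin\dom q$.
\end{proof}

\section{Dedekind-finite sets in the extension}

In this section we show that all Dedekind-finite sets in $M$ are of the form that our sorts were designed to compare.

Fix a Dedekind-finite $X\in M$, a name $\dot X$ for it, and a set $K$ which is closed in $G$ and supports $\dot X$. Let $t=G\rest K$. By Lemma~\ref{lem:restriction} there is $h_0$ such that $(t,h_0)\in G$ forces that $\dot X$ is Dedekind-finite. Call a finite set $F$ of points of $G$ \emph{admissible} if $\pt(t)\subseteq F$ and $K\cup F$ is closed in $G$. The type of $G\rest(K\cup F)$ over $t$ is denoted by $\tp(F)$.

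\subsection{Removing parameters}

The following is the reason for having nodes of positive rank.

\begin{lemma}\label{lem:peel}
Every $x\in X$ is supported by $K\cup F$ for some admissible $F$.
\end{lemma}

\begin{proof}
Let $\dot x$ be a name for $x$, supported by a set $C\supseteq K$ which is closed in $G$, and let $p=G\rest C$. Fix a common witness $m$ for $K$, $p$ and $\pt(p)$. If $C\setminus K$ contains no parameters, then we are done. Otherwise let $c\subseteq C\setminus K$ be an $m$-cell of parameters of the largest possible level, and let $C'=C\setminus c$.

No set $\ran e_z$ with $z\in C$ meets $c$. For $z\in K$ this holds because $K$ is closed, and for the other $z$ it holds by the choice of the level. So $C'$ is closed. We show that $x$ is supported by $C'$. The lemma then follows by induction on the number of $m$-cells.

Take an $m$-cell $c'$ of the same rank as $c$ and disjoint from $C$. Let $p^2$ be the diagram obtained from $p$ by inserting $c'$ directly after $c$ and giving its nodes the same triple as those of $c$. Let $j\colon C\to C'\cup c'$ be the identity on $C'$ and canonical on $c$. Say that $h$ is \emph{good} if $(p,h)\in\PP$ and there is $k$, defined on a subset of $c'\times\omega_1$, such that
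\begin{equation}\label{eq:good}
(p^2,h\cup k)\Vdash\dot x=j\dot x.
\end{equation}

\begin{claim}
If $h_1\supseteq h_0$ and $(p,h_1)\Vdash\dot x\in\dot X$, then $h_1$ has a good extension.
\end{claim}

\begin{proof}
Let $s$ be a root of rank one more than that of $c$, with $N_0(s)$ disjoint from $C$. Form a diagram $q$ from $p$ by replacing the interval $c$ with $N_0(s)$ in its standard order, and giving all the new nodes the triple of $c$. For $n<\omega$ let $j_n\colon p\to q$ be the embedding which is the identity on $C'$ and maps $c$ canonically onto $N_m(s\cat n)$.

The name $\langle j_n\dot x:n<\omega\rangle^\bullet$ is supported by $\dom q$. Since each $j_n$ fixes $K$ pointwise, the condition $(q,\bigcup_n j_nh_1)$ forces that this is a sequence in the Dedekind-finite set $\dot X$. Hence some extension of it forces $j_n\dot x=j_{n'}\dot x$ for some $n<n'$.

By Lemma~\ref{lem:restriction}, we can restrict that extension to the closed set $C'\cup j_n[c]\cup j_{n'}[c]$. Now move $j_n[c]$ to $c$ and $j_{n'}[c]$ to $c'$ by the canonical maps. The result is a condition as in \eqref{eq:good}, with $h\supseteq h_1$.
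\end{proof}

By Lemma~\ref{lem:restriction}, some $(p,h_1)\in G$ with $h_1\supseteq h_0$ forces $\dot x\in\dot X$. By the claim and density, there is a good $h$ with $(p,h)\in G$. Let $k$ witness this. We verify the hypothesis of Lemma~\ref{lem:gluing} for $C_0=C'$.

Suppose that $e$ fixes $C'$ pointwise and $e(p,h)\in G$. Take $r\in G$ whose domain contains $C\cup e[C]$. Let $j^*$ be the identity on $C'$ and map $c$ canonically onto an $m$-cell $c^*$ outside $\dom r$. Insert $c^*$ directly after the last element of $c\cup e[c]$. The sets $c$ and $e[c]$ lie in the same gap of $C'$, so this makes $\{r,j^*p\}$ a patchwork. Take a completion, and put the copy of $k$ on $c^*$. By Lemma~\ref{lem:extension}, after composing $j^*$ with an element of $\fix(\dom r)$, we may assume that the resulting condition is in $G$.

Now extend each of $\id_C$ and $e$ to $C\cup c'$ by $j^*\circ j^{-1}$ on $c'$. Using Lemma~\ref{lem:basic}(1), we see that both extensions send $(p^2,h\cup k)$ to a member of $G$. By \eqref{eq:good}, $x=\dot x[j^*]=\dot x[e]$.
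\end{proof}

\subsection{Least supports}

\begin{lemma}\label{lem:least}
Let $F_1$ and $F_2$ be admissible. If $x$ is supported by both $K\cup F_1$ and $K\cup F_2$, then it is supported by $K\cup(F_1\cap F_2)$.
\end{lemma}

\begin{proof}
Let $C_i=K\cup F_i$ and $C_0=C_1\cap C_2$, and let $\dot x_i$ be a name for $x$ supported by $C_i$, for $i=1,2$. By Lemma~\ref{lem:restriction}, there is $(b,h)\in G$ which forces $\dot x_1=\dot x_2$ and has $\dom b=K\cup F$ for an admissible $F\supseteq F_1\cup F_2$. Note that $h=h\rest K$.

Call a cellular injection $e$ on $C_1$ a \emph{copy} if it fixes $C_0$ pointwise and $e(b\rest C_1)\in G$. By Lemma~\ref{lem:gluing}, it suffices to show that $\dot x_1[e]$ is the same for all copies. Say that two copies $e,e'$ are \emph{adjacent} if $\ran e\cap\ran e'=C_0$, and $e(u)<e'(v)$ and $e'(u)<e(v)$ whenever $u<v$ in $C_1$.

Suppose first that $e$ and $e'$ are adjacent, and take $r\in G$ whose domain contains both ranges. Extend $e$ and $e'$ to injections $g$ and $g'$ on $\dom b$, sending the remaining points to nodes of rank $0$ outside $\dom r$, so that $g$ and $g'$ agree on $C_2$ and $\ran g\cap\ran g'=g[C_2]$.

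For $w\in F\setminus F_1$, let $L_w=\{u\in C_1:u<w\}$. Insert $g(w)$ and $g'(w)$ directly after the last element of $e[L_w]\cup e'[L_w]$, or at the very bottom if $L_w$ is empty. Points inserted at the same place are ordered as their preimages are in $b$. By adjacency, the resulting order extends those of $g(b)$ and $g'(b)$. The pairwise intersections of the domains of $r$, $g(b)$ and $g'(b)$ are $e[C_1]$, $e'[C_1]$ and $g[C_2]$, so these three diagrams form a patchwork. By Lemma~\ref{lem:extension} we may assume that $g(b),g'(b)\in G$. Then
\[\dot x_1[e]=\dot x_2[g]=\dot x_2[g']=\dot x_1[e'].\]

Now let $e$ and $e'$ be arbitrary copies, and again take $r\in G$ containing both ranges. Let $v_1<\dots<v_n$ list $F_1\setminus F_2$, and let $w_i=\max\{e(v_i),e'(v_i)\}$. For $0\leq j\leq n$, let $e_j$ fix $C_0$ pointwise and send $v_i$ to a new point placed directly after $e(v_i)$ if $i\leq j$, and directly after $w_i$ if $i>j$. Define $e'_j$ from $e'$ in the same way. All the new points are distinct, and those at the same place are ordered arbitrarily.

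The images of $b\rest C_1$ under these maps form a patchwork together with $r$, all the intersections being $C_0$. So by Lemma~\ref{lem:extension} we may assume that they are all copies. Consecutive terms of
\[e,\ e_n,\ \dots,\ e_0,\ e'_0,\ \dots,\ e'_n,\ e'\]
are adjacent. Indeed, the places used by two consecutive terms form increasing sequences which differ in at most one coordinate. Hence $\dot x_1[e]=\dot x_1[e']$.
\end{proof}

By the last two lemmas, every $x\in X$ has a least admissible $F$ such that $K\cup F$ supports $x$. For $\nu\colon T_t\to\omega$ in $V$, let
\[X_\nu=\{(a_F,i):F\text{ is admissible and }i<\nu(\tp(F))\}.\]

\begin{prop}\label{prop:normal}
There is $\nu\colon T_t\to\omega$ in $V$ such that $M$ contains a bijection $X_\nu\to X$.
\end{prop}

\begin{proof}
Choose $\beta$ so that all names appearing in names appearing in $\dot X$ are in $\HS_\beta$. For bounded $C$, let $\dot H_C$ be the $\bullet$-name of the set of all names in $\HS_{\beta+1}$ supported by $C$. Then $\pi\dot H_C=\dot H_{\pi[C]}$. The value of $\dot H_C$ is forced to be well-orderable, since any enumeration of those names in $V$ gives a name supported by $C$.

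If $x\in X$ has a name $\dot x$ supported by $C$, then $\{(r,\dot y):\dot y\in\HS_\beta,\ r\Vdash\dot y\in\dot x\}$ is such a name in $\HS_{\beta+1}$. So the elements of $X$ supported by $C$ are exactly those in $\dot H_C^G$.

For each $\tau\in T_t$, fix a representative $b_\tau\leq t$ and let $F_\tau=\pt(b_\tau)$. Say that $h$ \emph{settles} $\tau$ if $(t,h)\leq(t,h_0)$ and there are finitely many names $\dot x_{\tau,i}$, supported by $K\cup F_\tau$, which $(b_\tau,h)$ forces to list without repetitions the set
\[\dot X\cap\dot H_{K\cup F_\tau}\setminus\bigcup\{\dot H_{K\cup F}:\pt(t)\subseteq F\subsetneq F_\tau,\ K\cup F\text{ is closed in }b_\tau\}.\]
If $(t,h)\leq(t,h_0)$, then $(b_\tau,h)$ forces this set to be well-orderable and Dedekind-finite, hence finite. So some extension of $(b_\tau,h)$ forces that particular names list it. Restricting that extension to $K\cup F_\tau$ by Lemma~\ref{lem:restriction}, we see that $h$ has an extension which settles $\tau$.

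There are only countably many types, so $h$ has an extension which settles all of them. By density there is such an $h$ with $(t,h)\in G$. In $V$, fix the corresponding names and let $\nu(\tau)$ be their number. The name
\[\{(\pi(b_\tau,h),((\dot a_{\pi[F_\tau]},\check\imath)^\bullet,\pi\dot x_{\tau,i})^\bullet):\tau\in T_t,\ i<\nu(\tau),\ \pi\in\fix(K)\}\]
is supported by $K$. For $\pi\in\fix(K)$, we have $\pi(b_\tau,h)\in G$ exactly when $\pi$ maps $F_\tau$ increasingly onto an admissible set $F$ of type $\tau$. In that case $\pi\dot x_{\tau,i}$ depends only on $F$ and $i$, and the values of these names list the elements of $X$ whose least admissible set is $F$. So the value of our name is a bijection $X_\nu\to X$.
\end{proof}

\subsection{Comparability}

\begin{thm}\label{thm:main}
In $M$ there is an infinite linearly ordered Dedekind-finite set, and any two Dedekind-finite sets are comparable.
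\end{thm}

\begin{proof}
The first part is Proposition~\ref{prop:A}. Given two Dedekind-finite sets, choose $K$ to support names for both. By Proposition~\ref{prop:normal}, it is enough to compare $X_{\nu_0}$ and $X_{\nu_1}$ for some $\nu_0,\nu_1\colon T_t\to\omega$ in $V$. Say that $t$ has level $n$, and let $d=\hat\nu_1-\hat\nu_0$. Since $\sU_t$ is an ultrafilter, we may assume by symmetry that $d\geq0$ on a set in $\sU_t$.

If $\{\tau:d(\tau)\geq N\}\in\sU_t$ for all $N$, let $\varepsilon=1$. Otherwise $d$ has a constant value $N$ on a set in $\sU_t$. In that case let $\varepsilon=0$, and increase by $N$ the value of $\nu_0$ at the type of $t$ itself. This adds $N$ to $\hat\nu_0$ everywhere, and it only enlarges $X_{\nu_0}$. In both cases $\sigma=(n+1,t,\nu_0,\nu_1,\varepsilon)\in\Sigma_{n+1}$.

As $\Phi_n$ is $n$-satisfiable, there is $r\leq t$ of level $n$ such that $d(\tp(r/\id_K))$ is non-negative, and is $0$ if $\varepsilon=0$. So we can add to $r$ a single parameter $z$ with $\sigma_z=\sigma$ and $e_z=\id_K$. This gives a diagram $q\leq t$, and by Lemma~\ref{lem:extension} we may assume that $q\in G$.

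For $p\leq q$, write $f^p_z$ for the injection that $p$ assigns to $z$. The name
\[\{((p,h),((\dot a_F,\check\imath)^\bullet,(\dot a_{F'},\check\imath')^\bullet)^\bullet):p\leq q,\ f_z^p(F,i)=(F',i')\}\]
is supported by $\dom q$. The maps $f_z^p\colon X_{\nu_0}(\id_K,p)\to X_{\nu_1}(\id_K,p)$, for $p\in G$ below $q$, form a directed family of injections. Every admissible set is contained in the domain of such a $p$. Hence the value of this name is an injection $X_{\nu_0}\to X_{\nu_1}$.
\end{proof}

\begin{cor}\label{cor:con}
If $\ZF$ is consistent, then so is $\ZF$ together with the statement that there is an infinite Dedekind-finite set and the Dedekind-finite cardinals are linearly ordered.\qed
\end{cor}

\section{The arithmetic of Dedekind-finite cardinals}

Finally, let us show that we also recover the arithmetical conclusion of Sageev's theorem. We work in $M$ throughout this section. Let $\Delta$ denote the Dedekind-finite cardinals, and let $I=[A]^{<\omega}$.

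\begin{definition}
The \emph{club filter} $\sC$ on $I$ is generated by the sets
\[C_g=\{F\in I:g(E)\subseteq F\text{ for all }E\subseteq F\},\]
for functions $g\colon I\to I$.
\end{definition}

Each $C_g$ is nonempty. Otherwise, iterating $F\mapsto F\cup\bigcup_{E\subseteq F}g(E)$ would give a strictly increasing sequence of finite sets, and the linear order of $A$ would turn this into an injection $\omega\to A$. The intersection of two generators is again a generator, so $\sC$ is a proper filter. Constant functions show that it contains $\{F:E\subseteq F\}$ for every $E\in I$.

\begin{thm}\label{thm:arithmetic}
In $M$, the club filter is an ultrafilter and $(\Delta,+,\cdot,\leq)$ is isomorphic to the ultrapower $\omega^I/\sC$. In particular, $\Delta$ is a proper elementary extension of the natural numbers.
\end{thm}

\begin{proof}
Call $X\subseteq I\times\omega$ \emph{fibred} if for each $E$ there are only finitely many $i$ with $(E,i)\in X$. Fibred sets are Dedekind-finite, since $A$ is Dedekind-finite and linearly ordered. By Proposition~\ref{prop:normal}, every cardinal in $\Delta$ is the cardinal of a fibred set. For fibred $X$ and $F\in I$, let
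\[X_F=\{(E,i)\in X:E\subseteq F\}\quad\text{and}\quad c_X(F)=|X_F|.\]
Below, ``almost everywhere'' refers to $\sC$.

Suppose that $u\colon X\to Y$ is an injection between fibred sets. Let $g(E)$ be the union of the first coordinates of all the values $u(E,i)$ and $u^{-1}(E,i)$. For $F\in C_g$ we have $u[X_F]=Y_F\cap\ran u$. Therefore
\begin{equation}\label{eq:count}
c_Y=c_X+c_{Y\setminus\ran u}\quad\text{almost everywhere.}
\end{equation}
If $W$ is fibred and nonempty, then $c_W>0$ almost everywhere. Together with Theorem~\ref{thm:main}, this shows that $|X|\mapsto[c_X]$ is a well-defined order embedding of $\Delta$ into the reduced power $\omega^I/\sC$.

This embedding preserves sums. It also preserves products. The map sending $((E,i),(E',i'))$ to $E\cup E'$ is finite-to-one on $X\times Y$, and we can enumerate its fibres using the order of $A$. This identifies $X\times Y$ with a fibred set whose counting function is $c_X\cdot c_Y$.

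To see that the embedding is onto, let $c\colon I\to\omega$. By M\"obius inversion there is $w\colon I\to\mathbb Z$ with $c(F)=\sum_{E\subseteq F}w(E)$. Let
\[Y=\{(E,i):i<w(E)\}\quad\text{and}\quad X=\{(E,i):i<-w(E)\},\]
so that $c=c_Y-c_X$. If there is an injection $u\colon X\to Y$, then $c=c_{Y\setminus\ran u}$ almost everywhere by \eqref{eq:count}. Otherwise $Y$ injects into $X$, so $c=0=c_\emptyset$ almost everywhere.

If $c$ is the characteristic function of a subset of $I$, then a fibred set $W$ with $c_W=c$ almost everywhere has at most one element. So $c$ is constant almost everywhere, and $\sC$ is an ultrafilter. \L o\'s's theorem for ultrapowers of $\omega$ needs no choice, since we can always take least witnesses. The extension is proper because $A$ is infinite.
\end{proof}

Our analysis only concerns the Dedekind-finite sets of $M$. It shows that each of them can be linearly ordered, but it says little about the other sets.

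\begin{quest}
Does $M$ satisfy the axiom of choice for families of finite sets, or even the Boolean Prime Ideal theorem?
\end{quest}

We were also careful to attach no generic information to the points themselves, and this is why the elements of $A$ are sets of subsets of $\omega_1$. If they were Cohen reals, then Lemma~\ref{lem:partition} would have to take their digits into account.

\begin{quest}
Is it consistent relative to $\ZF$ that any two Dedekind-finite sets are comparable and there is an infinite Dedekind-finite set of reals?
\end{quest}

\end{document}
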